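\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Wr}{{\rm Wr}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\dlog}{{\rm dlog}\,}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Finiteness of algebraic fundamental groups\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the algebraic local fundamental group of a klt singularity is finite in every dimension and every characteristic. More generally, this holds for the complement, in a log canonical singularity, of any closed subset of codimension at least two which contains no log canonical center. Resolution of singularities is not assumed.
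\end{abstract}

\tableofcontents
\bigskip
\noindent{\bf MSC class}: 14B05, 14F35, 14G17, 14J45.

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge0$. Koll\'ar conjectured that a complex klt singularity has finite local fundamental group \cite{Kol11}. Xu proved this for the algebraic fundamental group, together with the analogue for the smooth locus of a log Fano variety \cite{Xu}. Braun settled the topological statement, even for the smooth locus of a neighborhood of the point \cite{Braun}, and Xu and Zhuang bounded the order of the group by means of the normalized volume \cite{XZ}.

These proofs use vanishing theorems or the minimal model program. For $p>0$, finiteness is known for strongly $F$-regular singularities \cite{CST}, for klt surfaces \cite{CY}, and for klt threefolds with $p>5$ \cite{CS20}. Our first theorem removes the restrictions on the dimension and the characteristic. It also weakens the klt assumption.

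By a {\it Galois cover} we mean the normalization in a finite Galois extension of the function field. We call a Galois cover $\pi:Y\to X$ of a pair $(X,\Delta)$ {\it crepant} if the divisor $\Delta_Y$ defined by $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$ is effective.

\begin{thm}\label{t-local}
Let $(X,\Delta)$ be a log canonical pair over $k$, and let $Z\subsetneq X$ be a closed subset containing no log canonical center. Let $R$ be the henselization of $X$ at a closed point $x\in Z$. Then the crepant Galois covers of $\Spec R$ which are \'etale outside $Z$ have bounded degree. In particular, if ${\rm codim}\,Z\ge2$, the algebraic fundamental group $\hat\pi_1(\Spec R\setminus Z)$ is finite.
\end{thm}

Thus the punctured spectrum and the smooth locus of any klt singularity of dimension at least two have finite algebraic fundamental group. Wild covers are included. Taking $Z=\{x\}$, we see that the algebraic local fundamental group of a log canonical singularity of dimension at least two can be infinite only if $x$ is itself a log canonical center. The cone over an elliptic curve shows that this exception is needed. The closest earlier result beyond the klt case seems to be the transformation rule for splitting ratios of $F$-pure rings \cite[Theorem C]{CS19}.

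Here is the global counterpart.

\begin{thm}\label{t-global}
Let $(X,\Delta)$ be a projective log canonical pair over $k$ with $-(K_X+\Delta)$ ample, and let $Z\subsetneq X$ be a closed subset containing no log canonical center. Then the crepant Galois covers of $X$ which are \'etale outside $Z$ have bounded degree. In particular, the smooth locus of a klt log Fano variety has finite algebraic fundamental group.
\end{thm}

Our substitute for vanishing theorems is an inequality for Wronskians, which detects log discrepancies and is preserved when filtrations are averaged. In Section \ref{s-lct} we use it to show that $Z$ has positive log canonical threshold, which would be immediate given a log resolution. In Section \ref{s-fin} we construct on each cover an almost invariant filtration of small colength. The plan of averaging filtrations to reach an invariant one comes from \cite{XZ}, and the degeneration of powers of the ideal of a smooth point comes from \cite{LX}. We do not treat topological fundamental groups or mixed characteristic, and our bound on the degree is not sharp.

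\section{Log discrepancies and Wronskians}

\noindent{\bf Notation and Convention:} A pair consists of a normal variety $X$ and a $\mathbb Q$-divisor $\Delta\ge0$ with $K_X+\Delta$ $\mathbb Q$-Cartier. The terms klt, log canonical and log canonical center refer to all prime divisors $E$ on normal birational models. Unless stated otherwise, valuations are real valued and trivial on $k$. A valuation is {\it divisorial} if it equals $c\cdot\ord_E$ with $c>0$. Its restriction to a subfield is then divisorial or trivial. The value group of $v$ is $\Gamma_v$.

\medskip
Let $K$ be the function field of an $n$-dimensional variety, or the fraction field of the henselization of a normal such variety at a closed point. Fix $0\ne\omega\in(\Omega^n_{K/k})^{\otimes r}$. For $v=c\cdot\ord_E$ put $A(v)=c(1+\ord_E(\omega)/r)$. If $\omega$ generates $\mathcal O_X(r(K_X+\Delta))$, this is the log discrepancy. We call $u=(u_1,\dots,u_n)$ {\it adapted} to $v$ if $u_1$ is a uniformizer and the residues of $u_2,\dots,u_n$ form a separating transcendence basis of $k(E)$. Writing $\dlog u=\bigwedge du_i/u_i$, we then have $A(v)=\frac1rv(\omega/(\dlog u)^r)$. For any valuation $v$ put
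$$J(v)=\sup_f\ \tfrac1r\,v\big(\omega/(\dlog f)^r\big),$$
where $f$ runs over the separating transcendence bases of $K$. This is a version of Temkin's K\"ahler seminorm \cite{Tem}. We have $J(v)=A(v)$ for divisorial $v$.

For $\ell\ge1$ set $N=\binom{\ell+n}{n}$ and $D=\binom{\ell+n}{n+1}$, so that $\ell N=(n+1)D$ and $\sum_{|\alpha|\le\ell}\alpha_i=D$. Let $I\subset K\otimes_kK$ be the diagonal ideal, and let $j(f)$ be the class of $1\otimes f$ modulo $I^{\ell+1}$. If $\partial^\alpha$ are the Hasse derivatives for a separating transcendence basis $u$, then
$$j(f_1)\wedge\dots\wedge j(f_N)=\det(\partial^\alpha f_i)_{|\alpha|\le\ell}\cdot(du_1\wedge\dots\wedge du_n)^D\in(\Omega^n_{K/k})^{\otimes D}.$$
When $r\mid D$, which happens for infinitely many $\ell$, we divide this by $\omega^{D/r}$ and obtain the {\it Wronskian} $\Wr(f_1,\dots,f_N)\in K$. It is $k$-multilinear, and multiplying all $f_i$ by $g$ multiplies it by $g^N$. It is regular along $E$ if the $f_i$ are and $\ord_E\omega\le0$. In adapted coordinates $\ord_E(\partial^\alpha f)\ge\ord_E(f)-\alpha_1$, so for divisorial $v$
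\begin{equation}\label{e-wr}
v(\Wr(f_1,\dots,f_N))\ge\sum v(f_i)-D\,A(v).
\end{equation}
Using $1$-jets, put $[f_0,\dots,f_n]=(j(f_0)\wedge\dots\wedge j(f_n))^r/\omega$. Then
\begin{equation}\label{e-mon}
\Wr(\text{monomials of degree $\ell$ in }f_0,\dots,f_n)=\pm[f_0,\dots,f_n]^{D/r}.
\end{equation}
Indeed, we may assume $f_0=1$. After a unitriangular change, the matrix of jets is block triangular, with the symmetric powers of the Jacobian matrix as diagonal blocks. Replacing $\omega$ by a power, we assume that $r=D$ for some $\ell$, so brackets are Wronskians.

An {\it order function} on a $k$-algebra $S$ is a map $\varphi:S\to\mathbb R\cup\{\infty\}$ with $\varphi(0)=\infty$, $\varphi(k^*)=0$, $\varphi(f+g)\ge\min(\varphi(f),\varphi(g))$ and $\varphi(fg)\ge\varphi(f)+\varphi(g)$. Then $\hat\varphi(f)=\lim\varphi(f^m)/m\ge\varphi(f)$ is an order function. It is {\it homogeneous}: $\hat\varphi(f^m)=m\hat\varphi(f)$.

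Suppose that $S$ has fraction field $K$ and is closed under Wronskians. We call $\varphi$ {\it $a$-admissible} if $\hat\varphi$ is finite on $S\setminus\{0\}$ and all Wronskians satisfy
$$\varphi(\Wr(f_1,\dots,f_N))\ge\sum\varphi(f_i)-aD.$$

\begin{lem}\label{l-val}
Let $\varphi$ be $a$-admissible on $S$. There is $0\ne g_0\in S$ such that for every $0\ne g\in g_0S$, some valuation $v$ of $K$ satisfies $v\ge\hat\varphi$ on $S$, $v(g)=\hat\varphi(g)$ and $J(v)\le a$. We can take $g_0=1$ if $S$ contains the ring of a smooth affine model of $K$ on which $\omega$ has no zeros or poles.
\end{lem}

\begin{proof}
Apply admissibility to (\ref{e-mon}), divide by $D$ and let $\ell\to\infty$. This shows that $\mu=\hat\varphi$ satisfies
\begin{equation}\label{e-jac}
\mu([f_0,\dots,f_n])\ge r\Big(\sum\mu(f_i)-a\Big).
\end{equation}
We now use the smoothing argument of \cite[Theorem 1.2.1]{Ber}. If $\mu$ is a homogeneous order function and $\mu(h)<\infty$, then $\mu_h(f)=\lim_m(\mu(fh^m)-m\mu(h))$ is another one, $\mu_h\ge\mu$, and $\mu_h(hf)=\mu(h)+\mu_h(f)$. It inherits (\ref{e-jac}), since multiplying all $f_i$ by $h$ multiplies the bracket by $h^{r(n+1)}$.

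Consider the homogeneous order functions $\mu\ge\hat\varphi$ which satisfy (\ref{e-jac}) and $\mu(gf)=\hat\varphi(g)+\mu(f)$ for all $f$. One of them is $\hat\varphi_g$, and by Zorn's lemma there is a maximal one $v$. Then $v_h=v$ whenever $v(h)<\infty$, so $v(fh)=v(f)+v(h)$ for all $f,h$.

It remains to choose $g_0$ so that the prime ideal $\{v=\infty\}$ is zero, for then (\ref{e-jac}) gives $J(v)\le a$. Take a finitely generated $S_0\subset S$ such that $K$ is separable algebraic over its fraction field and $\omega$ is defined over that field. Take $g_0\in S_0$ such that $S_0[1/g_0]$ is smooth and $\omega$ has no zeros or poles on it. If $\{v=\infty\}\neq0$, it meets $S_0$ in a nonzero prime $\mathfrak n\not\ni g_0$. As $k$ is perfect, there are $f_1\in\mathfrak n$ and $f_2,\dots,f_n\in S_0$ such that $[1,f_1,\dots,f_n]$ is a unit at $\mathfrak n$. This contradicts (\ref{e-jac}).
\end{proof}

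\begin{lem}\label{l-approx}
Let $K/k$ be finitely generated and $v$ a nontrivial valuation with $J(v)<\infty$. Let $F\subset K$ be a subfield on which $v$ is divisorial or trivial. Given $g_1,\dots,g_l\in K^*$ and $\epsilon>0$, there is a divisorial $w$ such that $w|_F=v|_F$, $A(w)<J(v)+\epsilon$, $|w(g_i)-v(g_i)|<\epsilon$, and $w(g_i)$ has the same sign (positive, zero or negative) as $v(g_i)$.
\end{lem}

\begin{proof}
Fix $g$ with $v(g)>0$, lying in $F$ if $v|_F$ is nontrivial. We may assume that the $g_i$ include $g$ and generators of a normal affine model of $F$ on which $v$ has a center of codimension at most one.

The assertion without the bound on $A$ is elementary. Take a projective model of $K$ on which the $g_i$, and finitely many functions $g_i^b/g^c$ which pin down the ratios $v(g_i)/v(g)$, are morphisms to $\mathbb P^1$. Take a divisorial valuation $v'$ having the same center as $v$, scaled so that $v'(g)=v(g)$. We will deform such a $v'$.

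Let $\eta>0$ be small. Choose $f=(f_1,\dots,f_n)$ computing $J(v)$ up to $\eta$, and add $\omega/(\dlog f)^r$ to the $g_i$. Put $\theta_i=f_i\partial/\partial f_i$. Replacing $f_i$ by $h$ in the definition of $J$ gives $v(\theta_ih)\ge v(h)-\eta$ for all $h\in K$. We claim that, with $C=n\max(p,1)$,
$$v(f^\alpha\partial^\alpha h)\ge v(h)-C\eta|\alpha|.$$
If $p=0$, this follows from $f^\alpha\partial^\alpha=\prod\binom{\theta_i}{\alpha_i}$. If $p>0$, the projections of $K=\bigoplus_{0\le\beta_i<p}K^pf^\beta$ are polynomials of degree at most $n(p-1)$ in the $\theta_i$. Iterating, for a power $q$ of $p$ the projections of $K=\bigoplus_{0\le\beta_i<q}K^qf^\beta$ lower $v$ by at most $n(q-1)\eta$. If $q>\max\alpha_i$, then $f^\alpha\partial^\alpha$ acts on each summand by a constant. For $\alpha\ne0$ we can take $q\le p|\alpha|$, and the claim follows.

Choose $\rho\in\mathbb Q\,v(g)$ with $C\eta<\rho<2C\eta$. Extend valuations to $K(z_1,\dots,z_n)$ as Gauss valuations, giving each $z_i$ the weight $\rho$. By the claim, the Taylor homomorphism $\tau(h)=\sum f^\alpha\partial^\alpha h\cdot z^\alpha$ maps $K$ to the $v$-completion of $K(z)$, and $v(\tau(h)-h)>v(h)$ for $h\ne0$.

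Write $K=k(f)(y)$, let $P(f,Y)$ be the minimal polynomial of $y$, and write $g_i=Q_i(f,y)$ with $Q_i\in k(f)[Y]$. Let $y_m\in K[z]$ be the truncations of $\tau(y)$, and put $f'=(f_i(1+z_i))_i$. As $m\to\infty$, the coefficients of $P(f',y_m+T)$ and $Q_i(f',y_m+T)$ converge. For $P$, the constant term tends to zero and the linear coefficient has a nonzero limit. So for large $m$, Hensel's lemma gives a root $y'$ of $P(f',Y)$ so close to $y_m$ that $Q_i(f',y')/g_i-1$ has positive value for all $i$. For a fixed such $m$, this uses only finitely many strict inequalities among the values of elements of $K$. Hence it also holds for a divisorial $v'$ as above which is close enough to $v$ on a suitable finite set.

We obtain an embedding $\iota$ of $K$ into the $v'$-completion of $K(z)$, with $\iota(f)=f'$ and $v'(\iota(g_i)/g_i-1)>0$. Put $w=v'\circ\iota$. It is divisorial, being the restriction of a divisorial valuation of $K(z)(y')$, and $w(g_i)=v'(g_i)$. It has the same center as $v'$ on the model of $F$, so $w|_F=v|_F$. The derivation $(1+z_i)\partial/\partial z_i$ of the completion lowers values by at most $\rho$, and by separability it induces $\theta_i$ on $\iota(K)$. So $w(\theta_ih)\ge w(h)-\rho$. For $u$ adapted to $w$ we have $\dlog u=\det(\theta_iu_j/u_j)\,\dlog f$. Therefore $A(w)\le\frac1rw(\omega/(\dlog f)^r)+n\rho$, which gives the required bound.
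\end{proof}

In particular, (\ref{e-wr}) holds for every valuation, with $J$ in place of $A$.

\section{Positivity of log canonical thresholds}\label{s-lct}

\begin{prop}\label{p-lct}
Let $(X,\Delta)$ be log canonical and let $Z\subsetneq X$ be a closed subset containing no log canonical center. There is $c>0$ such that $A(v)\ge c\,v(I_Z)$ for every divisorial $v$ with a center on $X$.
\end{prop}

We minimize $A$ one variable at a time, playing a Lipschitz estimate against the integrality of log discrepancies. This use of integrality is in the spirit of \cite{Ked}.

Let $y_1,\dots,y_M\in K^*$ generate $K/k$. Let $\mathcal U$ be the set of divisorial $w$ with all $w(y_i)\ge0$, and assume that $A\ge0$ on $\mathcal U$. A {\it coordinate subfield} is a subfield $F\ne k$ generated by algebraically independent elements among the $y_i$. Its {\it codimension} is $e={\rm trdeg}(K/F)$. For a divisorial valuation $u$ of $F$ put
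$$\Psi(u)=\inf\{A(w)\mid w\in\mathcal U,\ w|_F=u\}\in[0,\infty].$$

Given such a $w$, let $\tilde F\subset\tilde K$ be the fraction fields of the associated graded rings of $F\subset K$, and let $\tilde f$ be the initial form of $f$. Then ${\rm trdeg}(\tilde K/k)=n$ and ${\rm trdeg}(\tilde K/\tilde F)=e$. If $\omega=h\,(\dlog x)^r$ with $x$ adapted to $w$, we equip $\tilde K$ with $\tilde\omega=\tilde h\,(\dlog\tilde x)^r$, which does not depend on $x$. The operators $x^\alpha\partial^\alpha$ do not lower $w$ and induce the corresponding operators on $\tilde K$. Hence
\begin{equation}\label{e-init}
\Wr(\tilde f_1,\dots,\tilde f_N)\text{ is zero or the initial form of }\Wr(f_1,\dots,f_N).
\end{equation}

For $a>0$, an {\it $a$-gauge over $\tilde F$} is an increasing family $U=(U_m)_{m\in\mathbb R_{\ge0}}$ of $\tilde F$-subspaces of $\tilde K$ such that
\begin{enumerate}
\item $1\in U_0$, $U_mU_{m'}\subset U_{m+m'}$ and $\Wr(U_{m_1},\dots,U_{m_N})\subset U_{\sum m_i+aD}$;
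\item $\tilde y_i\in U_1$, and the ring $U_\infty=\bigcup U_m$ contains the initial forms of all elements of $k[y_1,\dots,y_M]$.
\end{enumerate}
Then $-\inf\{m\mid f\in U_m\}$ is an $a$-admissible order function on $U_\infty$. We put
$$\vol(U)=\sup_{l,T}\ \lim_{j\to\infty}\frac{\dim_{\tilde F}T^j}{(lj)^e},$$
where $l>0$ and $T\subset U_l$ is a finite dimensional $\tilde F$-subspace. Let $\Sigma(U)$ be the set of valuations $\mu$ of $\tilde K$ with $J(\mu)\le a$ and $\mu\ge-m$ on each $U_m$. They are trivial on $\tilde F$.

\begin{lem}\label{l-sat}
The spaces $U^\sharp_m=\{f\in U_\infty\mid\mu(f)\ge-m\text{ for all }\mu\in\Sigma(U)\}$ form an $a$-gauge, and $\vol(U^\sharp)=\vol(U)$.
\end{lem}

\begin{proof}
The first claim follows from (\ref{e-wr}) and $U_m\subset U^\sharp_m$. Take $g_0\in U_{l_0}$ as in Lemma \ref{l-val}, and let $f\in U^\sharp_l$. Applying that lemma to $f^bg_0$ gives $(f^bg_0)^i\in U_{i(bl+l_0+1)}$ for $i\gg0$. Using this for a basis of $T\subset U^\sharp_l$, we get
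$$g_0^{\lceil j/b\rceil}\,T^j\subset U_{j(l+(l_0+1)/b)+O(1)}\qquad(j\to\infty).$$
Use these subspaces in the definition of $\vol(U)$, and let $j$ and then $b$ tend to infinity.
\end{proof}

\begin{prop}\label{p-min}
For each $e$ there are an integer $Q_e>0$ and a positive nonincreasing function $\sigma_e$ such that the following hold whenever $F$ has codimension $e$ and $\Psi(u)<\infty$.
\begin{enumerate}
\item The infimum $\Psi(u)$ is attained and lies in $Q_e^{-1}\Gamma_u$.
\item It is attained by some $w$ for which every $a$-gauge over $\tilde F$ has volume at least $\sigma_e(a)$. We call such a $w$ good over $u$.
\end{enumerate}
\end{prop}

\begin{proof}
There are finitely many coordinate subfields, so we may fix $F$. If $e=0$, then $u$ has finitely many extensions, with ramification indices at most $[K:F]$, and we can take $\sigma_0=1$. Let $e>0$, assume the result for $e-1$, and write $Q=Q_{e-1}$, $\sigma=\sigma_{e-1}$. Normalize $\Gamma_u=\mathbb Z$. The constants below do not depend on $u$.

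For each $y_i$ transcendental over $F$ we have the Gauss extension of $u$ to $F(y_i)$, with $y_i$ of weight zero. Let $\beta\in Q^{-1}\mathbb Z\cup\{\infty\}$ be the least value of $\Psi$ at these Gauss extensions. Fix one such $y=y_i$. For divisorial extensions $c$ of $u$ to $F(y)$ with $c(y)\ge0$, put
$$\Psi^\flat(c)=\min(\Psi(c),\beta)\in Q^{-1}\Gamma_c\cup\{\infty\}.$$
Then $\Psi(u)=\inf_c\Psi^\flat(c)$.

We recall MacLane's description of these valuations \cite{Mac}. Each $c$ is reached from the Gauss extension along finitely many {\it edges}. An edge starts at a divisorial valuation $c'$ and is given by a monic $P\in F[y]$, say of degree $\kappa$. It consists of the valuations
$$c_\tau\Big(\sum a_iP^i\Big)=\min_i\big(c'(a_i)+i\tau\big),\qquad\deg a_i<\kappa,\quad\tau\ge\gamma_0:=c'(P).$$
We have $c_{\gamma_0}=c'$. Taking the successive degrees strictly increasing, $\Gamma_{c'}=\frac1{m_0}\mathbb Z$ with $m_0\le\kappa$, and $\Gamma_{c_\tau}=\frac1{m_0}\mathbb Z+\mathbb Z\tau$. For $\tau>\gamma_0$, the initial forms of the polynomials of degree less than $\kappa$ span a field $F'$ of degree $\kappa$ over $\tilde F$. The form $\tilde P$ is transcendental over $F'$, and $\widetilde{F(y)}=F'(\tilde P)$. As $[F(y):F(P)]=\kappa$, the fundamental inequality for valued fields gives:
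\begin{quote}
$(*)$ For $\tau>\gamma_0$, $c_\tau$ is the only extension of $u$ for which $P$ has value $\tau$ and initial form transcendental over $\tilde F$. The last condition is automatic if $\tau\notin\mathbb Q$.
\end{quote}

\noindent{\it Step 1: a volume estimate.} Let $c=c_\gamma$ with $\gamma>\gamma_0$ rational, or let $c$ be the Gauss extension for some $y_i$, in which case we put $P=y_i$, $\kappa=1$ and $F'=\tilde F$. Let $w$ be good over $c$ and $U$ an $a$-gauge over $\tilde F$. Suppose that $t=\tilde P^{\pm1}$ lies in $U_\infty$, and that $\mu(t)\ge-\rho$ for all $\mu\in\Sigma(U)$, where $\rho>0$. We claim that
\begin{equation}\label{e-vol}
\vol(U)\ge\frac{\kappa\,\sigma(a+(n+1)\rho)}{2^e\rho}.
\end{equation}
By Lemma \ref{l-sat} we may replace $U$ by $U^\sharp$, so $t\in U_\rho$ and $F'\subset U_0$. Put $F_1=F'(t)$. Since $(j(t)-t)^{\ell+1}=0$, the $\ell$-jet of an element of $F'[t]$ is an $F_1$-linear combination of jets $j(\theta t^i)$ with $\theta\in F'$ and $i\le\ell$. Clearing denominators and using $\ell N=(n+1)D$, we see that $(F_1U_m)_m$ is an $(a+(n+1)\rho)$-gauge over $F_1$.

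As $w$ is good, for any $\sigma'<\sigma(a+(n+1)\rho)$ there is a finite dimensional $T\subset U_l$ with $\dim_{F_1}F_1T^j\ge\sigma'(lj)^{e-1}$ for $j\gg0$. Replacing $T$ by a power, we may make $l$ arbitrarily large. Let $T_1=\sum_{0\le i\le l/\rho}F't^i$. Then $TT_1\subset U_{2l}$ and
$$\dim_{\tilde F}(TT_1)^j\ge\kappa j\lfloor l/\rho\rfloor\cdot\sigma'(lj)^{e-1}.$$
This proves (\ref{e-vol}).

\medskip
\noindent{\it Step 2: moving along an edge.} We claim that there are constants $\kappa_0,C\ge1$ such that, for rational $\gamma>\gamma_0$ and $\tau\ge\gamma_0$,
\begin{align}
\Psi^\flat(c_\tau)&\le\Psi^\flat(c_\gamma)+\tfrac1{2Q}(\gamma-\tau)&&\text{if $\kappa>\kappa_0$ and $\tau<\gamma$},\label{e-out}\\
\Psi^\flat(c_\tau)&\le\Psi^\flat(c_\gamma)+C|\gamma-\tau|&&\text{if }\kappa\le\kappa_0.\label{e-lip}
\end{align}
We may assume $\tau\ne\gamma$ and $\Psi(c_\gamma)<\beta$. Let $w$ be good over $c_\gamma$.

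Fix a normal projective model $\bar X$ of $K$ on which the $y_i$ are morphisms to $\mathbb P^1$. Fix an effective ample Cartier divisor $H$ which bounds their poles, such that $\bar X\setminus H$ is smooth and $\omega$ has no zeros or poles there. Let $a\ge1$ be an integer with $A(\ord_E)\le a$ for all prime divisors $E\subset\bar X$. On the generic fiber $\bar X_F$ we have $h^0(mH)\le\Lambda m^e$ for some $\Lambda$ and all $m\ge1$.

If $\tau<\gamma$, put $t=P$ and $H'=H$. If $\tau>\gamma$, put $t=P^{-1}$ and $H'=(\kappa+1)H+{\rm div}(P)\ge H$ on $\bar X_F$. Let $V_m=H^0(\bar X_F,mH')\subset K$ and $B=\bigcup V_m\ni t$. Applying (\ref{e-wr}) to the components of $H'$ gives $\Wr(V_{m_1},\dots,V_{m_N})\subset V_{\sum m_i+aD}$. By (\ref{e-init}), the $\tilde F$-spans $U_m$ of the initial forms of $V_{\lfloor m\rfloor}$ form an $a$-gauge. Its volume is at most $\Lambda$ in the first case and $\Lambda(\kappa+1)^e$ in the second.

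Let $m(i)$ be the least $m$ with $\tilde t^{\,i}\in U_m$, and let $\rho_0=\lim m(i)/i$. Then (\ref{e-vol}) holds for every $\rho>\rho_0$. So we can choose $\kappa_0$ such that $\rho_0\ge2aQ$ in the situation of (\ref{e-out}), and then $C$ such that $\rho_0\ge a/C$ in the situation of (\ref{e-lip}). It remains to prove
\begin{equation}\label{e-move}
\Psi^\flat(c_\tau)\le A(w)+a|\gamma-\tau|/\rho_0.
\end{equation}

For $s\ge0$ define an order function on $B$ by
$$\varphi_s(f)=\sup\Big\{\min_i\big(w(f_i)-sm_i\big)\ \Big|\ f=\sum f_i,\ f_i\in V_{m_i}\Big\}.$$
It is at most $w$, restricts to $u$ on $F$, and is $(A(w)+as)$-admissible by multilinearity. Put $V_{-1}=0$ and $\delta_m(f)=\sup_{f'\in V_{m-1}}w(f-f')$. Then
$$\varphi_s(f)=\min_{m\ge0}\big(\delta_m(f)-sm\big).$$
For $\le$, group together the terms with $m_i<m$. For $\ge$, write $f$ as a telescoping sum of nearly optimal approximations from the $V_m$. If $f\in V_l$, only $m\le l$ matters. So $\hat\varphi_s(f)$ is continuous and nonincreasing in $s$ for each $f\ne0$. Since $\delta_{m(i)}(t^i)\le iw(t)$, we also get $\hat\varphi_s(t)\le w(t)-\rho_0s$. Thus there is a first $s_1\le|\gamma-\tau|/\rho_0$ with $\hat\varphi_{s_1}(t)=w(t)-|\gamma-\tau|$. We apply Lemma \ref{l-val} with $g_0=1$, in one of two ways.

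Suppose that $\hat\varphi_{s_1}(y_i)\ge0$ for all $i$. Let $s$ increase to $s_1$ along a sequence on which $\hat\varphi_s(t)$ is irrational. Take $v_s\ge\hat\varphi_s$ with $v_s(t)=\hat\varphi_s(t)$ and $J(v_s)\le A(w)+as_1$. By $(*)$, the restrictions of $v_s$ to $F(y)$ converge to $c_\tau$.

Otherwise let $s_0<s_1$ be the last value at which all $\hat\varphi_{s_0}(y_i)\ge0$. For some $i$, the number $\hat\varphi_s(y_i)$ is negative and tends to zero as $s$ decreases to $s_0$. Take $v_s$ as before, but with $v_s(y_i)=\hat\varphi_s(y_i)$. For $s$ near $s_0$, the terms of a given polynomial in $y_i$ over $F$ have distinct values. So $y_i$ is transcendental over $F$, and the restrictions of $v_s$ to $F(y_i)$ converge to the Gauss extension.

In either case let $v:B\to\mathbb R\cup\{\infty\}$ be a limit of the $v_s$ along an ultrafilter. It satisfies (\ref{e-jac}) with the constant $A(w)+as_1$, so it is a valuation of $K$ by the last paragraph of the proof of Lemma \ref{l-val}. It is nonnegative on $y_1,\dots,y_M$. Lemma \ref{l-approx} now shows that $\Psi(c_\tau)$, respectively $\beta$, is at most $A(w)+as_1$. This proves (\ref{e-move}).

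\medskip
\noindent{\it Step 3: proof of (1).} Let $c=c_\gamma$ with $\gamma>\gamma_0$ and $\Psi^\flat(c)<\infty$. Let $b$ be the denominator of $m_0\gamma$.

If $\kappa>\kappa_0$, move from $\gamma$ to $\gamma_0$ in steps of length $1/(m_0b)$. All values of $\Psi^\flat$ that occur lie in $\frac1{Qm_0b}\mathbb Z$, so by (\ref{e-out}) they do not increase.

If $\kappa\le\kappa_0$ and $b>2CQ$, let $m_0\gamma_-<m_0\gamma_+$ be the Farey parents of $m_0\gamma$, with denominators $b_\pm$. Thus $b_-+b_+=b$, $|\gamma-\gamma_\pm|=1/(m_0bb_\pm)$ and $\gamma_-\ge\gamma_0$. By (\ref{e-lip}), the integer
$$Qm_0\big(b_-\Psi^\flat(c_{\gamma_-})+b_+\Psi^\flat(c_{\gamma_+})-b\,\Psi^\flat(c_\gamma)\big)$$
is at most $2CQ/b<1$. So we can replace $\gamma$ by one of $\gamma_\pm$ without increasing $\Psi^\flat$. If $c$ minimizes $\Psi^\flat$, we can take $\gamma_-$.

Each move shortens the chain of edges or lowers $b$. We therefore end at a valuation with $[\Gamma_c:\mathbb Z]\le2CQ\kappa_0$. On such valuations the finite values of $\Psi^\flat$ lie in $Q_e^{-1}\mathbb Z_{\ge0}$ for a suitable $Q_e$. This proves (1).

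\medskip
\noindent{\it Step 4: proof of (2).} If $\Psi(u)=\beta$, take $w$ good over a Gauss extension which computes $\beta$, and apply (\ref{e-vol}) with $\rho=1$.

Suppose that $\Psi(u)<\beta$. By Step 3, the path from the Gauss extension to any minimizer of $\Psi^\flat$ contains a minimizer with $[\Gamma_c:\mathbb Z]\le2CQ\kappa_0$. Such a path has only finitely many points of this index. Hence there is a minimizer $c=c_\gamma$, with $\gamma>\gamma_0$, such that no $c_\tau$ with rational $\tau\in[\gamma_0,\gamma)$ is a minimizer. Let $w$ be good over $c$, and let $U$ be any $a$-gauge over $\tilde F$. By (\ref{e-vol}), it suffices to show that $\mu(\tilde P)\ge-(a+1)Q$ for all $\mu\in\Sigma(U)$.

If this fails, Lemma \ref{l-approx} gives a divisorial $\mu$, trivial on $\tilde F$, with $A(\mu)<a+1$ and $\mu(\tilde P)<-(a+1)Q$. It induces a divisorial valuation on the residue field of $w$. So $f\mapsto(w(f),\mu(\tilde f))$ is a rank two valuation of $K$ whose center has codimension two on all high enough models. Resolve the two-dimensional local ring at the center \cite{Lip}. We obtain a regular local ring with parameters $x_1,x_2$, where $x_1=0$ is the divisor of $w$, in which any prescribed finite set of functions consists of monomials times units. Complete $x_1,x_2$ by units to \'etale coordinates $x$.

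For small $s>0$, let $w_s$ be the monomial valuation with $w_s(x_i)=w(x_i)+s\mu(\tilde x_i)$ for $i=1,2$. For each fixed $f\in K^*$ and small $s$ we have $w_s(f)=w(f)+s\mu(\tilde f)$. When the weights are rational, taking $f=\omega/(\dlog x)^r$ gives
$$A(w_s)=A(w)+\tfrac sr\,\mu\big(\tilde\omega/(\dlog\tilde x)^r\big)\le A(w)+sA(\mu).$$
If $w(y_i)=0$, then $\tilde y_i$ is algebraic over $\tilde F$, because $A(w)<\beta$; hence $\mu(\tilde y_i)=0$. Thus $w_s\in\mathcal U$ for small $s$ with rational weights. We may assume that our local ring dominates the valuation ring of $u$, so $w_s|_F=u$. Put $\tau=w_s(P)$ and let $\pi$ be a uniformizer of $u$. For suitable $i>0$, the function $P^i/\pi^{i\tau}$ is a unit times a nontrivial monomial of weight zero. Its residue is therefore transcendental, and $(*)$ gives $w_s|_{F(y)}=c_\tau$.

Now choose $s$ so that $\tau=\gamma-1/b$, where $b$ is large and $\Gamma_c\subset\frac1b\mathbb Z$. The weights are then rational, and $\Psi(c_\tau)<\Psi(c)+1/(Qb)$. Both values of $\Psi$ lie in $\frac1{Qb}\mathbb Z$, so $c_\tau$ is a minimizer. This is a contradiction.
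\end{proof}

\begin{proof}[Proof of Proposition \ref{p-lct}]
We may assume that $X$ is affine and that $\omega$ generates $\mathcal O_X(r(K_X+\Delta))$. Let $g_1,\dots,g_l$ be nonzero generators of $I_Z$. It suffices to bound $A(v)$ from below when $v(I_Z)=v(g_i)=1$, for each $i$. As the $y$'s take generators of $\mathcal O(X)$, the function $g_i$, and all $g_j/g_i$. Let $F=k(g_i)$ and $u(g_i)=1$. By Proposition \ref{p-min}, $A(v)\ge\Psi(u)=A(w)$ for a divisorial $w$ which does not depend on $v$ and has its center in $Z$. By assumption $A(w)>0$.
\end{proof}

\section{Finiteness of algebraic fundamental groups}\label{s-fin}

We keep the notation of Theorem \ref{t-local}, and let $\omega$ generate $\mathcal O_X(r(K_X+\Delta))$ at $x$. Let $R\subset S$ be a crepant Galois cover with group $G$, \'etale outside $Z$. Then $S$ is local, with maximal ideal $\m$ and fraction field $K$. The pullback of $\omega$ has no zeros on $\Spec S$, so $S$ is closed under Wronskians. From now on, divisorial valuations of $R$ and $S$ are centered at the closed point. We write $A_R$ and $A_S$ for their log discrepancies.

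By Izumi's theorem \cite{Rees}, any two such valuations are bounded by multiples of each other. Call an order function {\it bounded} if it lies between two of them. We apply Lemma \ref{l-val}, then Lemma \ref{l-approx} on an \'etale neighborhood, and rescale slightly. This gives:
\begin{quote}
$(**)$ If $\varphi$ is bounded and $a$-admissible with $a\ge0$, then for any $f_1,\dots,f_l\in S$ and $\epsilon>0$ there is a divisorial $v$ with $v(f_i)\ge\varphi(f_i)$ and $A_S(v)<a+\epsilon$.
\end{quote}
The {\it midpoint} of two order functions on a local ring is
$$(\varphi_1*\varphi_2)(f)=\sup\Big\{\min_i\tfrac12\big(\varphi_1(f_i)+\varphi_2(f_i)\big)\ \Big|\ f=\sum f_i\Big\}.$$
It preserves boundedness by Izumi's theorem, and $a$-admissibility by multilinearity.

Let $\lambda_S(f)\in[0,\infty]$ be the supremum of $v(f)/A_S(v)$ over divisorial $v$, and put $\q=\{f\in S\mid\lambda_S(f)=\infty\}$. Define $\lambda_R$ and $\p\subset R$ in the same way. These ideals play the role of the minimal log canonical center.

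\begin{lem}\label{l-center}
The sets $\p$ and $\q$ are prime ideals, $I_Z\not\subset\p$, $\q\cap R=\p$ and $A_R\le A_S$. There are divisorial $w$ with $w(\q)\ge1$ and $A_S(w)$ arbitrarily small.
\end{lem}

\begin{proof}
Given $f_1,\dots,f_l\in\q$, choose $v_i$ with $v_i(f_i)\ge2^l$ and $A_S(v_i)<\epsilon$. Apply $(**)$ to an iterated midpoint of the $v_i$. We get $w$ with all $w(f_i)\ge1$ and $A_S(w)<2\epsilon$. This shows that $\q$ is an ideal and proves the last claim. The ideal is prime, since $\lambda_S(fg)\le\lambda_S(f)+\lambda_S(g)$. The same applies to $\p$, and Proposition \ref{p-lct} gives some $g\in I_Z\setminus\p$.

Let $E'$ over $S$ lie above $E$ over $R$, with ramification index $e$ and different exponent $\delta\ge e-1$. Then $A_S(\ord_{E'})=eA_R(\ord_E)+\delta-e+1$. As $S[1/g]$ is \'etale over $R[1/g]$, there are $a_i,b_i\in S$ and $l$ with $g^lf=\sum a_i{\rm Tr}(b_if)$ for all $f\in K$. Hence $\delta\le\ord_{E'}(g^l)$, and
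$$A_R\le A_S\le(1+l\lambda_R(g))A_R.$$
It follows that $\q\cap R=\p$.
\end{proof}

Put $\bar R=R/\p$, $\bar S=S/\q$ and $d=\dim\bar R\ge1$. The prime $\q$ is $G$-invariant and the cover is \'etale at $\p$. So the fraction field $\bar K$ of $\bar S$ is Galois over that of $\bar R$, with group $G$. Fix a generically separable Noether normalization $R_0\subset\bar R$, where $R_0$ is the henselization of $k[x_1,\dots,x_d]$ at the origin.

\begin{lem}\label{l-disc}
There is $h\in R\setminus\p$, independent of $S$, such that the divisor of $dx_1\wedge\dots\wedge dx_d$ on the normalization of $\bar S$ is at most ${\rm div}(h)$.
\end{lem}

\begin{proof}
For an \'etale algebra over the fraction field of a discrete valuation ring, let $\delta$ be the valuation of the discriminant of the integral closure, divided by the degree. For a prime $\p'\subset\p$, let $R'$ be the normalization of $R/\p'$, and let $L=S\otimes_R{\rm Frac}(R')$, a Galois \'etale algebra. We claim that at each prime divisor of $R'$, the number $\delta(L)$ is bounded independently of $S$. It vanishes except at the finitely many divisors over $Z$, so the case $\p'=\p$ implies the lemma.

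For $\p'=0$, the number $\delta$ is at most the coefficient of $\Delta$, since the cover is crepant. Assume the claim for $\p'$, and let $\p'\subset\p''\subset\p$ with $\p''/\p'$ of height one. Let $\mathfrak n\subset R'$ have height two, and let $T\to\Spec R'_{\mathfrak n}$ be a resolution \cite{Lip}.

We first bound $\delta(L)$ along each exceptional curve $E\subset T$. Take a generically separable Noether normalization $R_1\subset R'$. The normalization of $R_1$ in $L$ is free at $\mathfrak n\cap R_1$, being reflexive over a regular local ring of dimension two. By induction, its discriminant divisor divided by the degree is bounded. Pulling back this free algebra bounds $\delta(L/{\rm Frac}\,R_1)$ at the restriction of $\ord_E$. The tower formula for discriminants then bounds $\delta(L)$ along $E$.

Thus the normalization of $T$ in $L$ is finite and flat, and its discriminant divisor divided by $|G|$ is bounded. Let $\mathfrak d\subset R'$ lie over $\p''$. The local ring at a prime divisor of the normalization of $R'/\mathfrak d$ maps to one of the surfaces $T$, so pulling back bounds $\delta$ there.

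Finally, we descend along the fixed finite extension $R/\p''\subset R'/\mathfrak d$. For its separable part we use the tower formula again. A purely inseparable extension of a valuation ring $O$ is contained in some $O^{1/q}$. With valuations normalized to extend that of $O$, base change does not increase $\delta$, while base change to $O^{1/q}$ divides it by exactly $q$. So the bound descends, and the claim holds for $\p''$.
\end{proof}

Choose $h_1\in R\setminus\p$, depending on $S$, whose image lies in the conductor of $\bar S$. Write $N'=\binom{\ell+d}{d}$ and $D'=\binom{\ell+d}{d+1}$. By Lemma \ref{l-disc}, for every $\ell$ the operation
$$\Theta(f_1,\dots,f_{N'})=h_1h^{D'}\det(\partial_x^\alpha f_i)_{|\alpha|\le\ell}$$
preserves $\bar S$. It is $k$-multilinear and $G$-equivariant.

\begin{lem}\label{l-start}
For every integer $M\ge1$ there are order functions $\varphi$ on $S$ and $\psi\ge0$ on $\bar S$ such that
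\begin{enumerate}
\item $\varphi$ is bounded and $(2n+2)$-admissible;
\item $\psi\ge m$ on $\m^m\bar S$, and $\psi(\Theta(f_1,\dots,f_{N'}))\ge\sum\psi(f_i)-dD'$;
\item $\varphi(f)\ge\min(M,\psi(\bar f))$ for all $f\in S$;
\item the ideal $\{\psi\ge m\}$ has colength at most $\binom{m+d-1}{d}$ for all integers $m\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Tensor products are over $k$. We denote the diagonal ideals of $S\otimes S$ and $\bar S\otimes\bar S$ by $I$ and $\bar I$.

{\it Construction of $\psi$.} Let $\bar O$ be a valuation ring of $\bar K$, of any rank, which dominates $\bar S$ and has residue field $k$. Taylor expansion of the first factor gives a map $\bar S\otimes\bar K\to\bar K[[z_1,\dots,z_d]]$. Let $J_m=\bar I^m(\bar S\otimes\bar K)$ be the preimage of $(z)^m$. Define $\{\psi\ge m\}$ to be the image of $J_m\cap(\bar S\otimes\bar O)$ under reduction to $\bar S$.

Since $\partial^\alpha$ lowers the order of a power series by at most $|\alpha|$, and $\bar I$ reduces to the maximal ideal, (2) holds. The quotient of $\bar S\otimes\bar O$ by its intersection with $J_m$ is torsion free over $\bar O$ of rank $\binom{m+d-1}{d}$, which gives (4).

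Let $V\subset\bar S$ be a finite dimensional subspace mapping onto $\bar S/\m^M\bar S$. By Nakayama's lemma, $V\otimes\bar S$ maps onto the finite module $(\bar S\otimes\bar S)/\bar I^M$. So for $m\le M$, the ideal $\{\psi\ge m\}$ is the sum of $\m^m\bar S$ and the reduction of $J_m\cap(V\otimes\bar O)$.

{\it Construction of $\varphi$.} Let $w$ be a multiple of $\ord_E$ with $A_S(w)\le1$. Take adapted coordinates $u$ and a general closed point $\xi\in E$. Let $O$ be a valuation ring of $K$, contained in that of $w$, centered at $\xi$ and with residue field $k$. For $\Phi=\sum f_i\otimes b_i\in S\otimes K$ put
$$v(\Phi)=\min_\alpha\Big(w\Big(\sum_ib_iu^\alpha\partial^\alpha f_i\Big)+|\alpha|\Big).$$
This is the Gauss valuation of the Taylor series for $u_i\mapsto u_i(1+z_i)$, with each $z_i$ of weight one. It restricts to $w$ on both factors, and $v(I)\ge1$. Computing in the coordinates $z$, the $K$-multilinear extension of the Wronskian satisfies
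$$v(\Wr(\Phi_1,\dots,\Phi_N))\ge\sum v(\Phi_i)-(n+A_S(w))D.$$
Let $\varphi(f)$ be twice the supremum of $v(\Phi)$ over the lifts $\Phi\in S\otimes O$ of $f$. Then $\varphi\ge w$, and $\varphi$ satisfies the Wronskian inequality with constant $2n+2$. If $f\ne0$, some $\partial^\alpha f$ with $|\alpha|=\ord_\xi f$ is a unit at $\xi$. For any lift $\Phi$, the element $\sum b_i\partial^\alpha f_i$ is then a unit of $O$. Hence $\varphi\le2(1+w(u_1))\,\ord_\xi$, and (1) holds.

{\it Compatibility.} We choose $w$ and $\bar O$ so that (3) holds. The subspaces $J_m\cap(V\otimes\bar K)$, for $m\le M$, define a point in a product of Grassmannians. Lift its nonzero Segre--Pl\"ucker coordinates, after clearing denominators, to $b_1,\dots,b_l\in S\setminus\q$. Put $S_i=S[b_1/b_i,\dots,b_l/b_i]$, with image $\bar S_i\subset\bar K$. Over each $\bar S_i$ our subspaces extend to direct summands of $V\otimes\bar S_i$. Lift finitely many generators of these summands to $S\otimes S_i$.

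There is a single $b\in S\setminus\q$ such that every lift $\Phi$ belonging to level $m$ satisfies
$$(1\otimes b)\Phi\in I^m+\q\otimes S+S\otimes\q,$$
and such that each $\ker(S_i\to\bar S_i)$ has generators in $b^{-1}\q$. By Lemma \ref{l-center} and $\lambda_S(b)<\infty$, we can choose $w$ with $w(\q)\ge M$, $w(b)\le\frac12$ and $A_S(w)\le1$.

The ring $O$ contains some $S_i$. The generators of $\ker(S_i\to\bar S_i)$ have positive value, so the residue map $S_i\to k$ factors through $\bar S_i$. Choose $\bar O\supset\bar S_i$ inducing this map. Our lifts of level $m$ satisfy $v(\Phi)\ge m-\frac12$. Their reductions, together with $\m^m$ and $\q$, span the preimage of $\{\psi\ge m\}$ in $S$. As $v(I^m)\ge m$ and $2(m-\frac12)\ge m$ for $m\ge1$, this proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-local}]
Put $C=(2n+3)\lambda_R(h)$ and $B=\lceil2^d(d+C+1)\rceil$. These do not depend on $S$. We will show that
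$$|G|\le4(2B)^d.$$
Put $C_1=(2n+3)\lambda_R(h_1)$, take an integer $m>C_1$, and let $L=2Bm+4$.

We first make $\psi$ almost invariant. The function $\psi^L=\min(\psi,L)$ defines a filtration of the finite dimensional space $\bar S/\m^L\bar S$. Let $a_i$ be its jumps, with multiplicities, and set $\mathcal E(\psi)=\sum(L-a_i)^2$. For the functions of Lemma \ref{l-start},
$$\mathcal E(\psi)\le\mathcal E_0:=L^2\binom{L+d-1}{d}.$$
Suppose that $|\psi^L(f)-\psi^L(gf)|>1$ for some $f\in\bar S$ and $g\in G$. Any two filtrations have a common adapted basis. Let $a_i$ and $b_i$ be the values of $\psi^L$ and $\psi^L\circ g$ on such a basis. Some $|a_i-b_i|$ exceeds one, so
$$\mathcal E\big(\psi*(\psi\circ g)\big)\le\sum\Big(L-\frac{a_i+b_i}2\Big)^2=\mathcal E(\psi)-\frac14\sum(a_i-b_i)^2<\mathcal E(\psi)-\frac14.$$
We then replace $\varphi$ and $\psi$ by their midpoints with $\varphi\circ g$ and $\psi\circ g$. This preserves (1) and (2) of Lemma \ref{l-start}, and it preserves (3) with $M/2$ in place of $M$.

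The process stops after at most $4\mathcal E_0$ steps, a bound independent of $M$. So we obtain $\varphi$ and $\psi$ which satisfy (1)--(3) for as large an $M$ as we wish, with
\begin{equation}\label{e-inv}
\mathcal E(\psi)\le\mathcal E_0,\qquad|\psi^L(f)-\psi^L(gf)|\le1\quad\text{for all }f\in\bar S,\ g\in G.
\end{equation}

Next we bound $\psi$ on $R_0$. Take $\ell=2m$, so that $D'\le mN'$. By $(**)$ and $A_R\le A_S$, we have $\varphi(h_1h^{D'})\le C_1+CD'$. Choosing $M$ larger than this number, we get the same bound for $\psi(h_1h^{D'})$.

Let $0\ne f\in R_0$ have multiplicity at most $m$, and let $x^\alpha$ be its lowest monomial in the graded lexicographic order. For $|\gamma|\le2m$, put $f_\gamma=x^{\gamma-\alpha}f$ if $x^\alpha\mid x^\gamma$, and $f_\gamma=x^\gamma$ otherwise. The matrix of jets of the $f_\gamma$ is triangular at the origin with nonzero diagonal, so its determinant is a unit. The first case occurs at least $\binom{m+d}{d}\ge N'/2^d$ times. Hence (2) gives
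$$2^{-d}N'\psi(f)\le C_1+(C+d)D',\qquad\text{so}\qquad\psi(f)\le Bm.$$

Finally, choose a basis $s_1,\dots,s_{|G|}\in\bar S$ of $\bar K$ over ${\rm Frac}\,\bar R$. Choose $s'_j\in\bar S$ and $0\ne s\in R_0$ with ${\rm Tr}(s_is'_j)=s\delta_{ij}$, and let $m_0$ be the multiplicity of $s$. These choices do not depend on $m$. Let $f=\sum f_is_i$, where the $f_i\in k[x_1,\dots,x_d]$ have degree at most $m-m_0$. If $\psi(f)\ge L/2=Bm+2$, then by (\ref{e-inv}) every conjugate of $f$ has order at least $Bm+1$. So does $sf_j={\rm Tr}(s'_jf)\in R_0$, which forces $f_j=0$ for all $j$. Therefore
$$|G|\binom{m-m_0+d}{d}\le\dim_k\bar S/\{\psi\ge L/2\}\le\frac{4\,\mathcal E(\psi)}{L^2}\le4\binom{L+d-1}{d}.$$
Letting $m\to\infty$ gives $|G|\le4(2B)^d$.

If ${\rm codim}\,Z\ge2$, every Galois cover which is \'etale outside $Z$ is crepant. So the finite quotients of the profinite group $\hat\pi_1(\Spec R\setminus Z)$ have bounded order, and the group is finite.
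\end{proof}

\begin{proof}[Proof of Theorem \ref{t-global}]
We may assume $\dim X\ge1$. Let $C$ be the affine cone defined by the section ring of an ample Cartier divisor $-r(K_X+\Delta)$. Let $\Delta_C$ be the cone over $\Delta$, and let $Z_C$ be the union of the vertex and the cone over $Z$. Let $T\to C$ be the contraction of the zero section $X_0$ of the corresponding line bundle on $X$. The $\mathbb Q$-Cartier divisor $K_C+\Delta_C$ pulls back to $K_T+\Delta_T+(1-\frac1r)X_0$.

Let $v$ be a divisorial valuation with a center on $C$. If $v$ is trivial on $k(X)$, it is given by a point of the generic fiber of $T\to X$, and $A_C(v)>0$. Otherwise, use coordinates adapted to $v|_{k(X)}$ and a fiber coordinate in the definition of $J$. This gives
$$A_C(v)\ge A_X(v|_{k(X)})+\tfrac1r\,v(X_0).$$
Thus $(C,\Delta_C)$ is log canonical, and $Z_C$ contains no log canonical center.

A crepant Galois cover of $X$ which is \'etale outside $Z$ induces a crepant Galois cover of $C$ of the same degree. It is \'etale outside $Z_C$ and has a single point over the vertex. Theorem \ref{t-local} bounds its degree.
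\end{proof}

\end{document}
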